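\documentclass[11pt, a4paper]{amsart}
\usepackage{mathpazo}
\usepackage{a4wide}
\usepackage{mathrsfs}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hb}{\mathrm{H}_\mathrm{b}}
\newcommand{\rhb}{\overline{\mathrm{H}}{}_\mathrm{b}}
\newcommand{\rhbc}{\overline{\mathrm{H}}{}_\mathrm{cb}}
\newcommand{\hil}{\mathscr{H}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\hg}{\widehat\gamma}
\newcommand{\hs}{\widehat\sigma}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Bounded cohomology of the regular representation]{The bounded cohomology of the regular representation in higher degrees}
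\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the bounded cohomology of a non-abelian free group with coefficients in its regular representation is infinite-dimensional in every degree $n\geq 3$. The same holds for acylindrically hyperbolic groups and for simple groups of rank one over local fields. For free groups, any non-zero uniformly convex module can be used instead. The classes are higher-degree versions of the universal path cocycle of a tree.
\end{abstract}

\maketitle

\section{Introduction}
Bounded cohomology detects negative curvature through the regular representation, but very little is known about this phenomenon beyond degree two.

The space $\hb^2(\Gamma,\ell^2(\Gamma))$ is non-zero for non-abelian free groups, for non-elementary hyperbolic groups and in fact for all acylindrically hyperbolic groups~\cite{MS1,MMS,Ham,HO}. This is the source of the orbit equivalence rigidity theorems of~\cite{MS2}. In higher degrees, Mineyev's theorem~\cite{Min} can provide classes for a hyperbolic group, but only up to its cohomological dimension. For a free group $F$, it has to our knowledge remained open whether $\hb^n(F,\ell^2(F))$ is non-zero for even one $n\geq 3$. Real coefficients are no guide: $F\times\ZZ$ has the same real bounded cohomology as $F$, and none at all with values in its regular representation.

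\smallskip

We settle this question in all degrees. Write $\rhb^n$ for the \textbf{reduced} bounded cohomology, that is, the quotient of $\hb^n$ by the classes of zero seminorm.

\begin{thm}\label{thm:reg}
Let $\Gamma$ be an acylindrically hyperbolic group, for instance a non-abelian free group.

Then $\rhb^n(\Gamma,\ell^p(\Gamma))$ is infinite-dimensional for all $n\geq 2$ and all $1\leq p<\infty$.
\end{thm}

The phenomenon is not confined to discrete groups.

\begin{thm}\label{thm:rank1}
Let $G$ be the group of rational points of a connected almost simple algebraic group of rank one over a local field, or the automorphism group of a regular tree of finite valency at least three.

Then $\rhbc^n(G,L^2(G))$ is infinite-dimensional for all $n\geq 3$.
\end{thm}

This applies to $\mathrm{SL}_2(\RR)$ and to $\mathrm{SL}_2(\mathbf{Q}_p)$, whose ordinary continuous cohomology vanishes above degree two. Non-vanishing in degree two is due to Monod and Shalom~\cite{MS1}. By contrast, the totally disconnected groups in Theorem~\ref{thm:rank1} have no continuous bounded cohomology in positive degrees with trivial coefficients~\cite{BM_tree}. For automorphism groups of regular trees, the case of \emph{irreducible} unitary coefficients was determined by Zhao~\cite{Zhao}.

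\medskip

Our starting point is the work of Bucher and Monod~\cite{BM_cup} on cup products. They assemble all Brooks quasimorphisms~\cite{Brooks} into one \textbf{universal class}, whose coefficients are indexed by the paths of a tree, and they compute with it on aligned tuples. The coefficient of a path $P$ is $\pm1$ when two points of a triple lie beyond the two ends of $P$ and the third projects to its interior.

We keep the two outer points, and we replace the inner point by $n-1$ inner points on which we evaluate a cocycle attached to $P$. The projection onto segments that underlies aligned chains~\cite{BM_tree} then turns the problem into one about intervals of integers. There we construct, in each degree, a summable family of cocycles together with a random simplex which singles out one of these cocycles \emph{although none of its faces does}. Since a primitive only sees the faces, it would have to be large on many coordinates at once.

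\medskip

For discrete groups, this argument needs very little from the coefficients. Recall that Hilbert spaces, and more generally uniformly convex spaces, have non-trivial type (see the preliminaries).

\begin{thm}\label{thm:type}
Let $\Gamma$ be an acylindrically hyperbolic group and $K$ its maximal finite normal subgroup. Let $V$ be a Banach $\Gamma$-module of non-trivial type and $v\in V$ a non-zero $K$-fixed vector.

Then, for all $n\geq 2$, the map
$$\hb^n(\Gamma,\ell^1(\Gamma))\longrightarrow\rhb^n(\Gamma,V)$$
induced by $\delta_g\mapsto gv$ has infinite-dimensional image.
\end{thm}

For $n=2$ and uniformly convex $V$, the infinite-dimensionality of $\hb^2(\Gamma,V)$ is the theorem of Bestvina, Bromberg and Fujiwara~\cite{BBF}. Neither hypothesis on $V$ can be omitted, since the cohomology vanishes when $V^K=0$ and when $V=\ell^\infty(\Gamma)$.

Although our concern is with modules such as $\ell^2(\Gamma)$, the trivial module is allowed in Theorem~\ref{thm:type}. For that module, see~\cite{Soma,FPS} in degree three, the preprint~\cite{Kas} for an announcement in degree four, and the discussion in~\cite{Bra}. Knowing that the classes come from $\ell^1(\Gamma)$ has the following consequence. For free groups and surface groups in degree three, it was recently obtained by Bucher and Frigerio~\cite{BF}; see~\cite{AB} for free groups in degree two.

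\begin{cor}\label{cor:ann}
Let $\Gamma$ be an acylindrically hyperbolic group and $n\geq2$. The classes in $\hb^n(\Gamma,\RR)$ whose cup product with every real class of positive degree vanishes form an infinite-dimensional space.
\end{cor}

\section{Preliminaries}
Banach spaces are real and modules are isometric. For a discrete group $\Gamma$, we compute $\hb^n(\Gamma,V)$ with bounded equivariant maps $\Gamma^{n+1}\to V$. The differential is $df=\sum_i(-1)^if\circ\partial_i$, where $\partial_i$ deletes the $i$th entry.

A Banach space has \textbf{non-trivial type} if there are $\rho>1$ and $C$ such that
\begin{equation}\label{eq:type}
\EE\Big\|\sum_i\varepsilon_iv_i\Big\|\leq C\Big(\sum_i\|v_i\|^\rho\Big)^{1/\rho}
\end{equation}
for all finite families of vectors, where the $\varepsilon_i$ are independent uniform signs. This property passes to the dual space, possibly with other constants~\cite[Chapter~13]{DJT}.

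\medskip

A \textbf{$k$-cocycle on a set} $I$ is a function $\gamma\colon I^{k+1}\to\RR$ with $d\gamma=0$. No invariance is required. If $\gamma$ is alternating, its \textbf{suspension} $\gamma^\pm$ is the alternating function of $k+3$ variables on $I\sqcup\{-,+\}$ which vanishes unless both new symbols occur, and which satisfies
$$\gamma^\pm(-,z_0,\ldots,z_k,+)=\gamma(z_0,\ldots,z_k)\qquad(z_i\in I).$$
The suspension is again a cocycle. Indeed, $d\gamma^\pm$ is alternating and vanishes unless both new symbols occur. On $(-,z_0,\ldots,z_{k+1},+)$, the two outer faces contribute nothing and the others add up to $-d\gamma(z_0,\ldots,z_{k+1})=0$.

\section{Cocycles on intervals of integers}\label{sec:int}
A \textbf{$k$-family} consists of a finite interval $S$ of positive integers, a finite set $Q$ and, for each $q\in Q$, an alternating $k$-cocycle $\gamma_q$ on an interval $I_q=\{l_q,\ldots,u_q\}\se S$. We give $\gamma_q$ the value zero on tuples not contained in $I_q$, although this extension need not be a cocycle. An alternating function is evaluated on a set of integers by listing that set in increasing order.

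\begin{prop}\label{prop:fam}
For every $k\geq0$ there are $A,\kappa>0$ with the following property. For every $\delta>0$ there is a $k$-family and a random pair $(\sigma,\qq)$, where $\sigma\se S$ has $k+1$ elements and $\qq\in Q$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\sum_{q\in Q}|\gamma_q(z)|\leq A$ for every tuple $z$;\label{it:sum}
\item $\EE\,|\gamma_\qq(\sigma)|\geq\kappa$;\label{it:big}
\item $\sum_\tau\max_{q\in Q}\Pr(\tau\se\sigma,\ \qq=q)\leq\delta$, where $\tau$ runs over the sets of $k$ integers.\label{it:hid}
\end{enumerate}
\end{prop}

Condition~\ref{it:hid} says that $\qq$ cannot be guessed from a face of $\sigma$. All three conditions are unaffected by translating $S$.

For $k=0$, take $Q=S=\{1,\ldots,m\}$ with $m\geq1/\delta$, and let $\gamma_q=1$ on $I_q=\{q\}$. With $\qq$ uniform and $\sigma=\{\qq\}$, the conditions hold for $A=\kappa=1$.

\medskip

Now let $k\geq1$ and suppose that we are given a $(k-1)$-family and a pair $(\sigma,\qq)$ satisfying \ref{it:sum}--\ref{it:hid}. We raise the degree by regarding the elements of $S$ as \emph{scales}. This device is familiar from the stepping-up lemma of Erd\H os and Hajnal in Ramsey theory~\cite[\S4.7]{GRS}.

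Put $R=8k+4$ and $N_s=R^{s+1}/2$. A \textbf{block of level} $s\geq0$ is an interval $[iN_s,(i+1)N_s)$ of $\ZZ$, with $i\in\ZZ$. The \textbf{height} of a finite set of integers is the least level of a block containing it, or $\infty$ if there is none. Given a tuple $y$ and a permutation $\pi$ of its indices, let $h_i^\pi$ be the height of $\{y_{\pi(0)},\ldots,y_{\pi(i)}\}$. For $q\in Q$, let $g_q(y)\in\{0,1\}$ be the parity of $\lfloor y/R^{l_q}\rfloor$. We define an alternating function on $\ZZ^{k+1}$ by summing over a barycentric subdivision:
\begin{equation}\label{eq:hat}
\hg_q(y_0,\ldots,y_k)=\sum_\pi\sgn(\pi)\,g_q(y_{\pi(0)})\,\gamma_q(h_1^\pi,\ldots,h_k^\pi).
\end{equation}
Three properties can be read off from this formula. First, $\hg_q(y)$ vanishes unless $y$ lies in a single block of level $u_q$, and it is invariant under translating $y$ by $N_{u_q}$. Secondly, it depends on each $y_i$ only through the block of level $l_q-1$ containing $y_i$. Finally, \ref{it:sum} implies
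\begin{equation}\label{eq:hatsum}
\sum_q|\hg_q(y)|\leq(k+1)!\,A.
\end{equation}

\begin{lem}\label{lem:coc}
The restriction of $\hg_q$ to any block of level $u_q$ is a cocycle.
\end{lem}

\begin{proof}
Let $y_0,\ldots,y_{k+1}$ lie in such a block. We evaluate in two ways the sum
$$\Delta=\sum_\pi\sgn(\pi)\,g_q(y_{\pi(0)})\,d\gamma_q(h_1^\pi,\ldots,h_{k+1}^\pi),$$
taken over the permutations of $\{0,\ldots,k+1\}$.

Expand $d\gamma_q$. For $1\leq i\leq k$, exchanging $\pi(i)$ and $\pi(i+1)$ affects no height other than $h_i^\pi$, so the terms omitting $h_i^\pi$ cancel in pairs. Grouping the terms that omit $h_{k+1}^\pi$ according to the value of $\pi(k+1)$, we find $\Delta=-d\hg_q(y)$.

On the other hand, we have $h_1^\pi\leq\cdots\leq h_{k+1}^\pi\leq u_q$. If $h_1^\pi\geq l_q$, all these heights lie in $I_q$ and the summand of $\Delta$ is zero. If $h_1^\pi<l_q$, then $g_q(y_{\pi(0)})=g_q(y_{\pi(1)})$, and exchanging $\pi(0)$ and $\pi(1)$ changes the sign of the summand. Hence $\Delta=0$.
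\end{proof}

We turn to the random simplex. Let $Y$ be the set of integers $\sum_{s\in S}\xi_sR^s$ with digits $\xi_s\in\{0,1\}$. The \textbf{comb} over a subset $\{s_1<\cdots<s_i\}$ of $S$ is the random set $\{y_0,\ldots,y_i\}\se Y$ obtained as follows. The point $y_0$ is uniform. For $r\geq1$, the point $y_r$ has the same digits as $y_0$ above $s_r$, the opposite digit at $s_r$, and new independent uniform digits below $s_r$.

Let $\hs$ be the comb over $\sigma$, drawn independently of $\qq$ once $\sigma$ is given. Let $t$ be an independent uniform element of $\{0,\ldots,N_{\max S}-1\}$.

\begin{lem}\label{lem:comb}
We have
$$\EE\,|\hg_\qq(\hs-t)|\geq\frac\kappa4\qquad\text{and}\qquad\sum_{\widehat\tau}\max_q\Pr(\widehat\tau\se\hs,\ \qq=q)\leq2\delta,$$
where $\widehat\tau$ runs over the sets of $k$ integers.
\end{lem}

\begin{proof}
Condition on $\qq=q$ and on $\sigma=\{s_1<\cdots<s_k\}$. For the first inequality we may assume $\sigma\se I_q$.

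Two points of $Y$ whose highest differing digit is $s$ are at a distance between $R^s/2=N_{s-1}$ and $2R^s$. In particular, the translate $\{y_0,\ldots,y_r\}-t$ lies in a block of level $s_r$ except for a proportion at most $4/R$ of the values of $t$. Suppose that it does so for every $r\geq 1$. Then every subset of $\hs-t$ with at least two elements has height $s_r$, where $r$ is the largest index occurring in it. Since $\gamma_q$ is alternating, only the permutations with $\max(\pi(0),\ldots,\pi(i))=i$ for all $i\geq1$ contribute to~\eqref{eq:hat}. These are the identity and the transposition of $0$ and $1$, so that
$$|\hg_q(\hs-t)|=|g_q(y_0-t)-g_q(y_1-t)|\cdot|\gamma_q(\sigma)|.$$
Write $l=l_q$. As $s_1\geq l$, the digits of $y_0$ and $y_1$ at $l$ differ with probability at least $1/2$. In that case $y_1-y_0$ is within $2R^{l-1}$ of an odd multiple of $R^l$. Hence $g_q(y_0-t)\neq g_q(y_1-t)$ except for a proportion at most $2/R$ of the values of $t$. Altogether, $|\hg_q(\hs-t)|=|\gamma_q(\sigma)|$ holds with probability at least
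$$\frac12\Big(1-\frac{4k+2}R\Big)=\frac14,$$
and the first inequality follows from~\ref{it:big}.

For the second, let $\nu_\tau$ be the law of the comb over $\tau$. Given $\sigma$, the set $\hs\setminus\{y_r\}$ has law $\nu_{\sigma\setminus\{s_r\}}$ for $r\geq1$. The set $\hs\setminus\{y_0\}$ has law $\nu_{\sigma\setminus\{s_1\}}$, because $y_1$ is uniform and agrees with $y_0$ above $s_1$. Therefore
$$\Pr(\widehat\tau\se\hs,\ \qq=q)\leq2\sum_\tau\nu_\tau(\widehat\tau)\,\Pr(\tau\se\sigma,\ \qq=q),$$
where $\tau$ has $k-1$ elements. Maximize over $q$, sum over $\widehat\tau$ and apply~\ref{it:hid}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fam}]
We complete the induction step. Fix a value of $t$ for which the conditional expectation of $|\hg_\qq(\hs-t)|$ is at least $\kappa/4$. The new indices are the pairs $(q,B)$, where $B$ is a block of level $u_q$ meeting $Y-t$. To $(q,B)$ we attach the restriction of $\hg_q$ to $B$. After a translation into the positive integers, this is a $k$-family by Lemma~\ref{lem:coc}.

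The new random pair consists of $\hs-t$ and of $(\qq,B)$, where $B$ is the block of level $u_\qq$ containing $y_0-t$. Adding $B$ to the index can only decrease the maxima in~\ref{it:hid}. Thus~\eqref{eq:hatsum} and Lemma~\ref{lem:comb} give \ref{it:sum}--\ref{it:hid} with constants $(k+1)!\,A$, $\kappa/4$ and $2\delta$.
\end{proof}

We shall always use Proposition~\ref{prop:fam} for a sequence $\delta_j\to0$, placing the corresponding families $(S_j,Q_j)$ on pairwise disjoint intervals $S_j$. From now on $Q$ denotes the disjoint union of the $Q_j$. Since the $S_j$ are disjoint, \ref{it:sum} holds for the sum over all of $Q$ with the same constant $A$, and so does~\eqref{eq:hatsum}.

\section{Path cocycles on the free group}\label{sec:free}
Let $F$ be free on $a,b$, identified with the vertex set of its Cayley tree. Fix $n\geq2$ and a sequence of $k$-families as above, with $k=n-2$.

Let $q\in Q$ and write $I_q=\{l,\ldots,u\}$. A \textbf{$q$-path} is an oriented path $P$ labelled by a word
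\begin{equation}\label{eq:word}
b^{e_{l-1}}\,a^l\,b^{e_l}\,a^{l+1}\,b^{e_{l+1}}\cdots a^u\,b^{e_u},\qquad e_i=\pm1.
\end{equation}
Its \textbf{sign} is $e(P)=e_{l-1}e_u$, and its \textbf{base point} $o(P)\in F$ is its second vertex. We define $\pr_P\colon F\to I_q\sqcup\{-,+\}$ by projecting to the nearest vertex of $P$ and then sending the first vertex to $-$, the last one to $+$, and the vertices of the run $a^i$ to $i$. Pulling back the suspension gives a cocycle
$$\omega_{q,P}(x_0,\ldots,x_n)=\gamma_q^\pm(\pr_Px_0,\ldots,\pr_Px_n).$$
Up to the order of the variables and of the sign that goes with it, the only configuration where it can be non-zero is this one:
\begin{center}
\setlength{\unitlength}{0.7cm}
\thicklines
\begin{picture}(12,2.6)
\put(1,1){\line(1,0){10}}
\put(1,1){\circle*{0.2}}\put(0.8,0.3){$x_0$}
\put(4,1){\circle*{0.2}}\put(3.8,0.3){$x_1$}
\put(5.6,0.3){$\cdots$}
\put(8,1){\circle*{0.2}}\put(7.6,0.3){$x_{n-1}$}
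\put(11,1){\circle*{0.2}}\put(10.8,0.3){$x_n$}
\put(2.8,1.5){\vector(1,0){6.4}}\put(5.8,1.8){$P$}
\end{picture}
\end{center}
Here the points are drawn after projection to $[x_0,x_n]$. For $n=2$ and $\gamma_q=1$, we recover the coefficient at $P$ of the universal cocycle of~\cite{BM_cup}.

\begin{lem}\label{lem:bnd}
For every $x\in F^{n+1}$, we have $\sum_q\sum_P|\omega_{q,P}(x)|\leq n(n+1)A$, where $P$ runs over the $q$-paths.
\end{lem}

\begin{proof}
A non-zero term determines indices $i\neq j$ with $\pr_Px_i=-$ and $\pr_Px_j=+$. Fix such a pair $(i,j)$. Then $P$ is an oriented sub-path of $[x_i,x_j]$. Let $z_0,\ldots,z_k$ be the projections of the remaining points to $[x_i,x_j]$, and let $m_r$ be the length of the maximal run of letters $a$ in $[x_i,x_j]$ containing $z_r$. These data do not depend on $q$ or $P$.

For a non-zero term, all $z_r$ are interior to $P$. Since $P$ begins and ends with a letter $b^{\pm1}$, it follows that $\pr_Pz_r=m_r$. The term thus has absolute value $|\gamma_q(m_0,\ldots,m_k)|$. Moreover $q$ determines $P$, because the run through $z_0$ has to be the run $a^{m_0}$ of~\eqref{eq:word}. By~\ref{it:sum}, the pair $(i,j)$ contributes at most $A$.
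\end{proof}

Given a bounded real sequence $\alpha=(\alpha_j)$ and signs $\varepsilon=(\varepsilon_q)_{q\in Q}$, we therefore obtain a bounded $F$-equivariant cocycle $c_{\alpha,\varepsilon}\colon F^{n+1}\to\ell^1(F)$ by setting
$$c_{\alpha,\varepsilon}(x)=\sum_j\alpha_j\sum_{q\in Q_j}\varepsilon_q\sum_Pe(P)\,\omega_{q,P}(x)\,\delta_{o(P)}.$$

\begin{prop}\label{prop:free}
Let $V$ be a Banach $F$-module of non-trivial type and $v\in V$ a unit vector. Let $c^v_{\alpha,\varepsilon}$ be the image of $c_{\alpha,\varepsilon}$ under $\delta_g\mapsto gv$. There is a choice of $\varepsilon$ such that, for all $\alpha$, the class of $c^v_{\alpha,\varepsilon}$ in $\hb^n(F,V)$ has seminorm at least $\kappa\limsup_j|\alpha_j|$.
\end{prop}

\begin{proof}
Choose $\varphi\in V^*$ of norm one with $\varphi(v)=1$. Fix $j$, write $S_j=\{m,\ldots,M\}$, and let $(\sigma,\qq)$ be the random pair of the $j$th family. Independently of it, choose independent uniform signs $e=(e_{m-1},\ldots,e_M)$. Put
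$$W=b^{e_{m-1}}\,a^m\,b^{e_m}\cdots a^M\,b^{e_M}$$
and let $o_i$ be the prefix of $W$ preceding the run $a^i$. Writing $\sigma=\{i_1<\cdots<i_{n-1}\}$, $l=l_\qq$ and $u=u_\qq$, we define a random aligned tuple and a random linear form by
$$x=(1,o_{i_1},\ldots,o_{i_{n-1}},W),\qquad\Phi=\sgn\big(\gamma_\qq(\sigma)\big)\,\varepsilon_\qq\,e_{l-1}e_u\;o_l\varphi,$$
with $\sgn(0)=0$. For a bounded $n$-cochain $f$, let $L_j(f)=\EE\,\Phi(f(x))$. Then $|L_j(f)|\leq\|f\|_\infty$. We evaluate $L_j$ on our cocycle and on $d\eta$, where $\eta$ is any bounded equivariant $(n-1)$-cochain.

\medskip
\textbf{The cocycle.} A path contributing to $c^v_{\alpha,\varepsilon}(x)$ is a sub-path of $[1,W]$ with $x_1,\ldots,x_{n-1}$ in its interior. It is oriented like $W$ because the exponents of $a$ are positive. Hence
$$c^v_{\alpha,\varepsilon}(x)=\alpha_j\sum_{q\in Q_j}\varepsilon_q\,e_{l_q-1}e_{u_q}\,\gamma_q(\sigma)\,o_{l_q}v.$$
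It follows that $L_j(c^v_{\alpha,\varepsilon})=\alpha_jX_j(\varepsilon)$, where $X_j$ involves only the signs indexed by $Q_j$ and $|X_j|\leq A$. Averaging over these signs removes the terms with $q\neq\qq$, so that
$$\EE_\varepsilon X_j=\EE\,|\gamma_\qq(\sigma)|\geq\kappa.$$

\medskip
\textbf{The outer faces.} Condition on $(\sigma,\qq)$. We may assume $\sigma\se I_\qq$, since otherwise $\Phi=0$. By equivariance, $(o_l\varphi)(\eta(\partial_ix))=\varphi(\eta(o_l\inv\partial_ix))$. The tuple $o_l\inv\partial_0x$ does not depend on $e_{l-1}$, and the tuple $o_l\inv\partial_nx$ does not depend on $e_u$. Because of the factor $e_{l-1}e_u$ in $\Phi$, these two faces contribute zero to $L_j(d\eta)$.

\medskip
\textbf{The inner faces.} The other faces are the tuples $x_\tau=(1,(o_i)_{i\in\tau},W)$, where $\tau\se\sigma$ has $n-2$ elements. Put $\mu(\tau,q)=\Pr(\tau\se\sigma,\ \qq=q)$. Collecting the terms with the same $\tau$ gives
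$$L_j(d\eta)=\EE_e\sum_\tau\Psi_{\tau,e}\big(\eta(x_\tau)\big),\qquad\Psi_{\tau,e}=\sum_{q\in Q_j}\varepsilon_q\,w(\tau,q,e)\,o_{l_q}\varphi,$$
for real numbers $w(\tau,q,e)$ that do not depend on $\varepsilon$ and satisfy $|w(\tau,q,e)|\leq\mu(\tau,q)$. Thus $|L_j(d\eta)|\leq Y_j(\varepsilon)\|\eta\|_\infty$, where $Y_j=\EE_e\sum_\tau\|\Psi_{\tau,e}\|$. We apply~\eqref{eq:type} in $V^*$, then H\"older's inequality, \ref{it:hid} and the identity $\sum_{\tau,q}\mu(\tau,q)=n-1$:
$$\EE_\varepsilon Y_j\leq C\sum_\tau\Big(\max_q\mu(\tau,q)\Big)^{1-1/\rho}\Big(\sum_q\mu(\tau,q)\Big)^{1/\rho}\leq C\,\delta_j^{1-1/\rho}(n-1)^{1/\rho}.$$
Call the right-hand side $\beta_j^2$, with $\beta_j>0$. Note that $\beta_j\to0$.

\medskip
The average of $X_j-Y_j/\beta_j$ over $\varepsilon$ is at least $\kappa-\beta_j$. For each $j$, fix signs on $Q_j$ achieving this bound; the choice involves neither $\alpha$ nor $\eta$. As soon as $\beta_j\leq\kappa$, we have $X_j\geq\kappa-\beta_j$ and $Y_j\leq\beta_jX_j\leq A\beta_j$. Consequently
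$$\|c^v_{\alpha,\varepsilon}-d\eta\|_\infty\geq|L_j(c^v_{\alpha,\varepsilon}-d\eta)|\geq(\kappa-\beta_j)|\alpha_j|-A\beta_j\|\eta\|_\infty,$$
and we let $j\to\infty$.
\end{proof}

\section{Proof of Theorems~\ref{thm:reg} and~\ref{thm:type}}
We use two known results. First, an acylindrically hyperbolic group $\Gamma$ contains a hyperbolically embedded subgroup $H=F\times K$, with $F$ free of rank two and $K$ the maximal finite normal subgroup of $\Gamma$; see~\cite[Theorem~6.14]{DGO} and~\cite{Osin}. Secondly, if $H$ is hyperbolically embedded in $\Gamma$, if $E$ is a normed $\Gamma$-module and if $n\geq2$, then every class in $\hb^n(H,E)$ that vanishes in ordinary cohomology is the restriction of a class in $\hb^n(\Gamma,E)$; this is~\cite[Corollary~2]{FPS}. Our group $H$ is virtually free, so the condition on ordinary cohomology is automatic.

\begin{proof}[Proof of Theorem~\ref{thm:type}]
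Normalize $v$ and choose $\varepsilon$ as in Proposition~\ref{prop:free}. Let $\chi\in\ell^1(\Gamma)$ be the uniform probability measure on $K$. Pull $c_{\alpha,\varepsilon}$ back along $H\to F$ and compose it with $\delta_g\mapsto g\chi$. As $K$ fixes every $g\chi$, the result is an $H$-equivariant bounded cocycle with values in $\ell^1(\Gamma)$. Its class extends to some $\xi_\alpha\in\hb^n(\Gamma,\ell^1(\Gamma))$.

The map $\ell^1(\Gamma)\to V$ sends $\chi$ to $v$. Hence the image of $\xi_\alpha$ in $\hb^n(\Gamma,V)$ restricts on $F$ to the class of $c^v_{\alpha,\varepsilon}$. Restriction does not increase seminorms, so it descends to reduced cohomology. By Proposition~\ref{prop:free}, the kernel of the linear map $\alpha\mapsto[c^v_{\alpha,\varepsilon}]\in\rhb^n(F,V)$ consists of sequences tending to zero. The classes $\xi_\alpha$ therefore span an infinite-dimensional subspace of $\rhb^n(\Gamma,V)$.
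\end{proof}

Theorem~\ref{thm:reg} for $p>1$ is the case $V=\ell^p(\Gamma)$ and $v=\chi$. The case $p=1$ follows too, since the map in Theorem~\ref{thm:type} factors through $\rhb^n(\Gamma,\ell^1(\Gamma))$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:ann}]
By Theorem~\ref{thm:type} for $V=\RR$, it suffices to consider a class represented by $\sum_gc(\cdot)(g)$, where $c$ is a bounded equivariant $n$-cocycle with values in $\ell^1(\Gamma)$. We use the coning argument of~\cite[\S4]{BF}. If $f$ is a bounded invariant real cocycle of degree $m\geq1$, then
$$(x_0,\ldots,x_{n+m-1})\longmapsto\sum_{g\in\Gamma}c(x_0,\ldots,x_n)(g)\,f(g,x_n,\ldots,x_{n+m-1})$$
is bounded and invariant. Each $c(\cdot)(g)$ is a cocycle and each $f(g,\cdot)$ is a primitive of $f$. The coboundary of this cochain is therefore $(-1)^n$ times the cup product.
\end{proof}

\section{Proof of Theorem~\ref{thm:rank1}}
There are no labels on the paths any more. Instead, we shall average over all positions of a block, which is the reason for the random translation in Lemma~\ref{lem:comb}.

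Let $X$ be the symmetric space of $G$, rescaled to be CAT($-1$), or the tree of $G$ in the totally disconnected case. Let $m$ be the volume, respectively the length measure. The action on $X$ is proper and cocompact, so the measure of the balls of any given radius is bounded above and away from zero. For a separable unitary representation $\hil$, the complex $L^\infty(X^{\bullet+1},\hil)^G$ computes the continuous bounded cohomology with its seminorm~\cite[7.5.3]{Monod}.

We write $(x|x')_y$ for the Gromov product based at $y$. Like every CAT($-1$) space, $X$ is strongly hyperbolic~\cite{NS}, which means that
\begin{equation}\label{eq:strong}
\big|e^{-(x|z)_y}-e^{-(x'|z)_y}\big|\leq e^{-(x|x')_y}\qquad(x,x',y,z\in X).
\end{equation}
Let $\lambda\colon\RR\to X$ be the axis of a maximal split torus, or any geodesic line in the case of a full automorphism group. The following replaces the signs $e_{l-1}$ and $e_u$.

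\begin{lem}\label{lem:spread}
For every $M$ there is $D$ with the following property. For each $s\in\RR$ there are $h_1,\ldots,h_M\in G$ which move every point of $\lambda([s,\infty))$ by at most one, and such that the sets $h_i\lambda((-\infty,s-D])$ are at mutual distance at least two. The same holds with $\lambda$ reversed.
\end{lem}

\begin{proof}
The translations along $\lambda$ in $G$ are cocompact, so it suffices to treat $s=0$. In the algebraic case, take distinct elements $h_i$ close to the identity in the unipotent radical of the stabilizer of $\lambda(+\infty)$. Their displacement along $\lambda$ is non-increasing, and the points $h_i\lambda(-\infty)$ are distinct. In the case of a full automorphism group, take elements fixing $\lambda([0,\infty))$ and sending $\lambda(-\infty)$ to distinct ends. In both cases, rays with distinct endpoints have tails far away from each other.
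\end{proof}

Fix $n\geq3$ and put $k=n-2$. Take a sequence of $(k-1)$-families as at the end of Section~\ref{sec:int}, and consider the associated functions $\hg_q$ of~\eqref{eq:hat}. Abbreviate $N(q)=N_{u_q}$. We place the intervals $S_j$ far enough out that $\sum_{q\in Q}1/N(q)\leq1$, and that every $N(q)$ is large compared to the hyperbolicity constant of $X$. Our coefficient module is the Hilbert sum
$$\hil=\bigoplus_{q\in Q}L^2(X\times X\times[0,1]),$$
with the trivial action on $[0,1]$.

Since the action on $X$ is proper, $\hil$ is a direct summand of a countable multiple of $L^2(G)$. After complexification, that multiple is isomorphic to $L^2(G)$ itself. Indeed, $G$ is unimodular and of type~I (see~\cite[Chapter~6]{BH} and~\cite[Chapter~III]{FN}), and it is non-amenable, so that almost every representation in its Plancherel decomposition has infinite dimension and hence infinite multiplicity. It is thus enough to prove that $\rhbc^n(G,\hil)$ is infinite-dimensional.

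\medskip

Let $q\in Q$ and $N=N(q)$. The role of a $q$-path is played by a triple $(y,y',\theta)$ with $\theta\in[0,1]$ and $|d(y,y')-N-20|\leq2$. For $x\in X$, let $\pr x$ be the integer part of
$$(x|y')_y-10-\theta,$$
replaced by the symbol $-$ if it is negative and by the symbol $+$ if it is at least $N$. We regard $\hg_q$ as a cocycle on the block $\{0,\ldots,N-1\}$ and define
$$c_q(x_0,\ldots,x_n)(y,y',\theta)=N^{-1/2}\;\hg_q^{\,\pm}(\pr x_0,\ldots,\pr x_n).$$
On all other triples, $c_q(x)$ is zero. Each $c_q$ is a measurable $G$-equivariant cocycle.

\begin{lem}\label{lem:bnd2}
The sum $\sum_q\|c_q(x)\|_2^2$ is bounded independently of $x\in X^{n+1}$.
\end{lem}

\begin{proof}
In this proof, implied constants do not depend on $x$, $q$ or the triple. At the cost of a factor $n(n+1)$, we only integrate over the triples for which $\pr x_0=-$, $\pr x_n=+$ and the other projections lie in the block.

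For such a triple, $(x_0|y')_y\leq11$ and $(x_n|y)_{y'}\leq12$. Put $t=\lfloor d(x_0,y)\rfloor$. Since $N$ is large, hyperbolicity shows that $y$ and $y'$ are within $O(1)$ of points of $[x_0,x_n]$ at distance $t+O(1)$ and $t+N+O(1)$ from $x_0$. Therefore the pairs $(y,y')$ with a given $t$ have measure $O(1)$. For $1\leq r\leq n-1$, let $z_r=\lfloor(x_r|x_n)_{x_0}\rfloor$. We shall use the standard estimate that the distance from $x_r$ to the point of $[x_0,x_n]$ with parameter $s$ is $d(x_r,[x_0,x_n])+|s-z_r|+O(1)$.

\medskip
\textbf{First case:} $t\leq z_r\leq t+N$ for all $r$. Then $\pr x_r=z_r+w_r-t$ for an integer vector $w$ belonging to a fixed finite set. For each $w$, the relevant values of $t$ are distinct modulo $N(q)$. The total contribution of $w$ is thus bounded by a constant times
$$\sum_q\frac1{N(q)}\sum_{t\bmod N(q)}|\hg_q(z+w-t)|^2.$$
Among finitely many indices $q$, all the periods $N(q)$ divide the largest one. Every partial sum is therefore an average over $t$ of $\sum_q|\hg_q(z+w-t)|^2$, which is bounded by~\eqref{eq:hatsum}.

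\medskip
\textbf{Second case:} $z_r<t$ for some $r$. Then $(x_0|x_r)_y\geq t-z_r-O(1)$, whereas the conditions on the projections require
$$(x_0|y')_y<10+\theta\leq(x_r|y')_y.$$
By~\eqref{eq:strong}, this confines $\theta$ to a set of measure $O(e^{-(t-z_r)})$. As $\hg_q$ is uniformly bounded, summing over $t>z_r$ gives a contribution $O(1/N(q))$. This is summable over $q$.

\medskip
\textbf{Third case:} $z_r>t+N$ for some $r$. Then $(x_n|x_r)_{y'}\geq z_r-t-N-O(1)$, and we need
$$(x_n|y)_{y'}\leq d(y,y')-N-10-\theta<(x_r|y)_{y'}.$$
The middle term is bounded, and we conclude as in the second case.
\end{proof}

For a bounded sequence $\alpha$, we now have a bounded equivariant cocycle $c_\alpha$ with values in $\hil$, whose component at $q\in Q_j$ is $\alpha_jc_q$. Theorem~\ref{thm:rank1} follows from the next statement, since it forces the kernel of $\alpha\mapsto[c_\alpha]\in\rhbc^n(G,\hil)$ to consist of sequences tending to zero.

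\begin{prop}
There is $\kappa'>0$ such that the class of $c_\alpha$ has seminorm at least $\kappa'\limsup_j|\alpha_j|$ for all $\alpha$.
\end{prop}

\begin{proof}
Let $\eta\in L^\infty(X^n,\hil)^G$. Fix $M$, and take $D\geq20$ as in Lemma~\ref{lem:spread}. For a given $j$, let $(\hs,\qq)$ be the random pair of Lemma~\ref{lem:comb} for the $j$th family, and let $N=N(\qq)$. Write $\hs=\{s_1<\cdots<s_{n-1}\}$ and set $s_n=-s_0=2N_{\max S_j}+10$. Given these data, choose the points $x_0,\ldots,x_n$ independently, with $x_r$ uniform in the unit ball around $\lambda(s_r)$.

Call $t\in\ZZ$ \textbf{good} if $\hs-t$ lies in $\{0,\ldots,N-1\}$ and each of its elements is at distance more than $D$ from the multiples of $N_{l_\qq-1}$. Let $B_t$ and $B'_t$ be the open balls of radius $1/2$ around $\lambda(t-10)$ and $\lambda(t+N+10)$. In the summand of $\hil$ indexed by $\qq$, consider the random vector
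$$\Phi=N^{-1/2}\sum_{t\text{ good}}\sgn\big(\hg_\qq(\hs-t)\big)\,\frac{\mathbf 1_{B_t\times B'_t\times[0,1]}}{m(B_t)\,m(B'_t)}.$$
There are at most $N$ terms and their supports are disjoint, so $\|\Phi\|\leq C_0$ for a constant $C_0$ depending only on $X$. The law of $x$ is absolutely continuous. Hence $L_j(f)=\EE\langle f(x),\Phi\rangle$ is defined on $L^\infty(X^{n+1},\hil)$ and has norm at most $C_0$.

\medskip
\textbf{The cocycle.} Let $t$ be good and $(y,y')\in B_t\times B'_t$. Moving three points by at most one changes their Gromov product by at most three. Therefore $\pr x_0=-$ and $\pr x_n=+$, and for the other indices $\pr x_r$ is within four of $s_r-t$. In particular, $\pr x_r$ and $s_r-t$ lie in the same block of level $l_\qq-1$. It follows that
$$L_j(c_\alpha)=\alpha_j\,\EE\,\frac1N\sum_{t\text{ good}}|\hg_\qq(\hs-t)|.$$
Every residue $t$ modulo $N$ with $\hg_\qq(\hs-t)\neq0$ has exactly one representative for which $\hs-t$ lies in $\{0,\ldots,N-1\}$. The condition involving $D$ excludes a proportion at most $(n-1)(2D+1)/N_{l_\qq-1}$ of the residues, and this tends to zero as $j\to\infty$. By Lemma~\ref{lem:comb} and~\eqref{eq:hatsum}, we obtain
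$$|L_j(c_\alpha)|\geq\big(\kappa/4-o(1)\big)\,|\alpha_j|.$$

\medskip
\textbf{The outer faces.} Condition on $(\hs,\qq)$. Let $U$ be the open $1/2$-neighbourhood of $\lambda((-\infty,s_1-D])$, and let $\mathbf 1_U$ act on $\hil$ by multiplication in the variable $y$. Then $\Phi=\mathbf 1_U\Phi$. Take $h_1,\ldots,h_M$ as in Lemma~\ref{lem:spread} for $s=s_1$. Let $\Omega_1$ and $\Omega_2$ be the products of the balls around $\lambda(s_1),\ldots,\lambda(s_n)$ of radius one and two respectively. Since $h_i\Omega_1\se\Omega_2$, equivariance gives
$$\int_{\Omega_1}\|\mathbf 1_U\,\eta\|^2\leq\int_{\Omega_2}\|\mathbf 1_{h_iU}\,\eta\|^2\qquad(i=1,\ldots,M).$$
The sets $h_iU$ are disjoint. Summing over $i$, we find $\EE\|\mathbf 1_U\,\eta(\partial_0x)\|^2\leq C_1\|\eta\|_\infty^2/M$, where $C_1$ depends only on $X$ and $n$. The face $\partial_nx$ is treated in the same way, using the variable $y'$ and the reversed line. These two faces contribute at most $2C_0(C_1/M)^{1/2}\|\eta\|_\infty$ to $|L_j(d\eta)|$.

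\medskip
\textbf{The inner faces.} Let $\eta_q$ be the components of $\eta$, and let $1\leq r\leq n-1$. Given $(\hs,\qq)$, the law of $\partial_rx$ depends only on the set $\widehat\tau=\hs\setminus\{s_r\}$. Let $\psi(\widehat\tau,q)$ be the expectation of $\|\eta_q\|^2$ for this law, so that $\sum_q\psi(\widehat\tau,q)\leq\|\eta\|_\infty^2$. By Lemma~\ref{lem:comb},
$$\sum_{r=1}^{n-1}\EE\|\eta_\qq(\partial_rx)\|^2=\sum_{\widehat\tau,q}\Pr(\widehat\tau\se\hs,\ \qq=q)\,\psi(\widehat\tau,q)\leq2\delta_j\|\eta\|_\infty^2.$$
As $\Phi$ lies in the summand indexed by $\qq$, the contribution of the inner faces to $L_j(d\eta)$ tends to zero with $\delta_j$.

\medskip
Letting $j\to\infty$, we arrive at
$$C_0\,\|c_\alpha-d\eta\|_\infty\geq\frac\kappa4\limsup_j|\alpha_j|-2C_0\Big(\frac{C_1}M\Big)^{1/2}\|\eta\|_\infty.$$
Since $M$ is arbitrary, the proposition holds with $\kappa'=\kappa/(4C_0)$. This also completes the proof of Theorem~\ref{thm:rank1}.
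\end{proof}

\end{document}
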